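# The proof-theoretic strength of the thin set theorems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the proof-theoretic ordinal of the thin set theorem $\mathsf{TS}^n_k$ for all $n,k\ge2$. If $k$ exceeds the ordered Bell number $F_{n-1}$, the principle is finitistically reducible. Otherwise its first-order part is Peano arithmetic, with exactly three exceptions: $\mathsf{TS}^3_3$ has the strength of $\mathsf I\Sigma_2$, and $\mathsf{TS}^4_{12}$ and $\mathsf{TS}^4_{13}$ have the strength of $\mathsf I\Sigma_3$. The full free set, thin set and rainbow Ramsey theorems, with the dimension universally quantified, are $\Pi_2$-conservative over $\mathsf{PRA}$. These results extend the Patey–Yokoyama theorem from pairs to all dimensions and answer two questions of Miyata and Yokoyama.

## 1. Introduction

The principle $\mathsf{TS}^n_k$ says that every $f:[\mathbb N]^n\to k$ omits a colour on some infinite set. Thus $\mathsf{TS}^n_2$ is Ramsey's theorem $\mathsf{RT}^n_2$, and the principles weaken as $k$ grows. We also consider the following.

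- $\mathsf{RT}^n_{<\infty,\ell}$: every finite colouring of $[\mathbb N]^n$ takes at most $\ell$ colours on some infinite set.
- $\mathsf{TS}$: for all $n$, every $f:[\mathbb N]^n\to\mathbb N$ omits a value on some infinite set.
- $\mathsf{FS}$: for all $n$ and $f:[\mathbb N]^n\to\mathbb N$, there is an infinite $H$ with $f(u)\notin H\setminus u$ for all $u\in[H]^n$.
- $\mathsf{RRT}$: for all $n,k$, every $f:[\mathbb N]^n\to\mathbb N$ taking each value at most $k$ times is injective on $[H]^n$ for some infinite $H$.

In the last three, $n$ is quantified inside the theory. Induction and collection schemes allow set parameters. A $\forall\Pi^0_m$ sentence has the form $\forall X\varphi(X)$ with $\varphi\in\Pi^0_m$.

### Previous results

The strength of Ramsey's theorem for pairs is now understood. Patey and Yokoyama [17] proved that $\mathsf{RT}^2_2$ is $\forall\Pi^0_3$-conservative over $\mathsf{RCA}_0$. Le Houérou, Levy Patey and Yokoyama proved $\Pi^1_1$-conservation over $\mathsf{RCA}_0+\mathsf B\Sigma_2+\mathsf{WF}(\varepsilon_0)$ [13] and $\forall\Pi^0_4$-conservation over $\mathsf{RCA}_0+\mathsf B\Sigma_2$ [14]. Hwang recently proved $\Pi^1_1$-conservation over $\mathsf{RCA}_0+\mathsf B\Sigma_2$ (see [16]).

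For $n\ge3$, Ramsey's theorem is equivalent to $\mathsf{ACA}_0$, but its weakenings need not be. Wang [19] showed that Friedman's principles $\mathsf{TS}$ and $\mathsf{FS}$, as well as $\mathsf{RRT}$, do not imply $\mathsf{ACA}_0$. Following Dorais et al. [5], Cholak and Patey [3] showed that $\mathsf{RT}^n_{<\infty,\ell}$ avoids cones exactly when $\ell$ is at least the Catalan number $C_{n-1}$.

Much less was known about proof-theoretic strength. To my knowledge, no upper bound below $\mathsf{PA}$ was known for any thin set or free set theorem in dimension at least 3. Miyata and Yokoyama [15] proved that $\mathsf{RT}^n_{<\infty,\ell}$ implies $\mathsf B\Sigma_{n+1}$, and asked:

1. For $\ell>C_{n-1}$, does $\mathsf{RT}^n_{<\infty,\ell}$ always fail to imply $\mathsf I\Sigma_{n+1}$?
2. Does every $\mathsf{TS}^{n+1}_k$ imply $\mathsf{RT}^n_{<\infty,m}$ for some $m$?

### New results

Let $F_m$ be the number of weak orders on $m$ objects, so $F_1,F_2,\ldots=1,3,13,75,541,\ldots$

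**Theorem A.** The theory
$$\mathsf{WKL}_0+\mathsf B\Sigma_2+\mathsf{FS}+\mathsf{TS}+\mathsf{RRT}+\{\mathsf{TS}^n_k:n\ge2,\ k>F_{n-1}\}$$
is $\forall\Pi^0_4$-conservative over $\mathsf{RCA}_0+\mathsf B\Sigma_2$, $\forall\Pi^0_3$-conservative over $\mathsf{RCA}_0$, and $\Pi_2$-conservative over $\mathsf{PRA}$.

**Theorem B.** For $n,k\ge2$, the strength of $\mathsf{RCA}_0+\mathsf{TS}^n_k$ is as follows.

| Case | Strength | Ordinal |
|---|---|---|
| $k>F_{n-1}$ | $\forall\Pi^0_3$-conservative extension of $\mathsf{RCA}_0$ | $\omega^\omega$ |
| $(n,k)=(3,3)$ | $\forall\Pi^0_3$-conservative extension of $\mathsf{RCA}_0+\mathsf I\Sigma_2$ | $\omega^{\omega^\omega}$ |
| $(4,12)$, $(4,13)$ | $\forall\Pi^0_3$-conservative extension of $\mathsf{RCA}_0+\mathsf I\Sigma_3$ | $\omega^{\omega^{\omega^\omega}}$ |
| all other cases | first-order part exactly $\mathsf{PA}$ | $\varepsilon_0$ |

For example, $\mathsf{TS}^5_{75}$ proves all of $\mathsf{PA}$, although by [3] it does not imply $\mathsf{ACA}_0$. With one more colour, $\mathsf{TS}^5_{76}$ is $\Pi_2$-conservative over $\mathsf{PRA}$.

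**Theorem C.** For each $n\ge2$ there is $\ell_n$ such that, for all $\ell\ge\ell_n$, the theory $\mathsf{RCA}_0+\mathsf{RT}^n_{<\infty,\ell}$ is $\forall\Pi^0_3$-conservative over $\mathsf{RCA}_0+\mathsf I\Sigma_n$. One can take $\ell_3=2$ and $\ell_4=11$. In these two dimensions, every smaller $\ell\ge1$ gives first-order part $\mathsf{PA}$.

**Theorem D.** For all $n\ge3$ and $k\ge2$, the theory $\mathsf{RCA}_0+\mathsf B\Sigma_2+\mathsf{TS}^n_k$ is not $\Pi_5$-conservative over $\mathsf{RCA}_0+\mathsf B\Sigma_2$.

So the level $\forall\Pi^0_4$ in Theorem A is optimal, and Hwang's theorem extends to no $\mathsf{TS}^n_k$ with $n\ge3$.

Recall that $\mathsf I\Sigma_{n+1}$ proves the consistency of $\mathsf I\Sigma_n$. Hence the answer to Question 1 is yes for $n=3$ and for all large $\ell$, but no in general: take $n=4$ and $6\le\ell\le10$. The answer to Question 2 is no whenever $n\ge2$ and $k>F_n$.

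(An implication to $\mathsf{RT}^2_{<\infty,1}$ from [5] is quoted in [15] with hypothesis $\mathsf{TS}^3_4$. Theorem A rules out that form; I understand the intended hypothesis to be $\mathsf{TS}^3_3$. The implication is not used here.)

### Methods

The upper bounds rest on a canonical Ramsey theorem for plays of the Kirby–Paris hydra game [11]. These plays are a form of Ketonen–Solovay large sets [9]. We combine the theorem with semiregular cuts [10, 17] and the apartness condition of [14]. The lower bounds use first-difference colourings, in the spirit of the Erdős–Hajnal stepping-up construction, on approximations to the true path of a priority tree.

We use standard facts from [7, 18], and Hirst's theorem that $\mathsf B\Sigma_2$ is equivalent over $\mathsf{RCA}_0$ to the infinite pigeonhole principle.

## 2. A canonical Ramsey theorem

All objects in this section are finite and all constructions are primitive recursive. The arguments take place in $\mathsf I\Sigma_1$.

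### Terms and runs

A *term* $t$ is a finite rooted tree in which the children of each node are ordered from left to right. Write $|t|$ for its number of nodes. The one-node term is $0$. If the immediate subtrees denote $\alpha_1,\dots,\alpha_q$ from left to right, then $t$ denotes $\omega^{\alpha_q}+\dots+\omega^{\alpha_1}$. A *subterm* is a set of nodes containing the root and closed under parents.

Put $\omega_0(r)=r$ and $\omega_{j+1}(r)=\omega^{\omega_j(r)}$. As a term, $\omega_j(r)$ is a path of $j+1$ nodes with $r$ leaves attached to its last node.

The *head* of $t\ne0$ is its leftmost leaf. Let $v$ be the parent of the head. For $N\ge1$, the *move* $t\mapsto t[N]$ first deletes the head.

- If $v$ is the root, nothing else happens. This move is an *output*.
- Otherwise the remaining subtree at $v$ is replaced by $N$ adjacent copies, with roots $v_1,\dots,v_N$. This move is an *expansion*.

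The *depth* of the move is the depth of the head, so outputs have depth 1. On Cantor normal forms, $t[N]$ is the usual predecessor or fundamental sequence operation.

A *run* of $t$ is a sequence $(N_1,\dots,N_m)$ with $t[N_1]\cdots[N_m]=0$ whose entries at outputs are strictly increasing. The entries at outputs are its *points*.

We will fix an increasing primitive recursive function $E$ with $E(x)\ge 2^x+x^2$. A sequence is *$s$-sparse above $b$* if $N_1\ge E^s(b)$ and $N_{i+1}\ge E^s(N_i)$ for all $i$, where $E^s$ is the $s$-th iterate. Subsequences inherit this property. We always assume $s\ge1$ and $b\ge2$.

**The basic example.** A run of $\omega^0$ is a single point. A run of $\omega^{r+1}$ is a number $N$ followed by $N$ runs of $\omega^r$. So the points of a run of $\omega^r$ are the leaves of a tree of height $r$. Let $d(x,y)\in\{1,\dots,r\}$ be one plus the depth of the meet of $x$ and $y$. The type of $x_1<\dots<x_m$ defined below carries exactly the information
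$$\big(d(x_1,x_2),\dots,d(x_{m-1},x_m)\big).\tag{1}$$
Theorem A needs only this case.

### Types

A *labelling* of a finite rooted tree $\Gamma$ is a map into a linear order that is weakly increasing away from the root. Its *pieces* are those connected components of its fibres that have at least two vertices. Each piece is a rooted tree.

For $|\Gamma|\ge2$, a *splitting tree* of $\Gamma$ is defined recursively. Its root is a labelling of $\Gamma$ onto $\{1,\dots,p\}$ for some $p\ge2$. Its immediate subtrees are splitting trees of the pieces of that labelling, one for each piece. By induction, it has fewer than $|\Gamma|$ vertices.

A *type on $\Gamma$ at a node $w$* of a term consists, recursively, of:

- a labelling $\lambda$ of $\Gamma$ by the children of $w$;
- for each piece $C$, a splitting tree $\Delta_C$ of $C$ and a type on $\Delta_C$ at the node $\lambda(C)$.

There are no types at a leaf. A *$t$-type of size $m$* is a type at the root of $t$ on the path $P_m=\{1,\dots,m\}$, rooted at 1. Types of a subterm of $t$ are also $t$-types.

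For an expansion we define a projection $\pi$ from $t[N]$-types to $t$-types. Let $v$ be the parent of the head of $t$, and let $w$ be the parent of $v$. The fibre of a first child is closed under parents, hence connected. Since $w$ is on the leftmost branch, it follows that a type contains at most one labelling by the children of $w$.

Let $C$ be the set of vertices receiving one of the labels $v_1,\dots,v_N$. It is closed under parents. The *support* of the type is the set $S$ of those $i$ for which $v_i$ occurs. To form the projection, relabel $C$ by $v$ and identify the nodes in each copy with their originals in $t$.

If $|S|\le1$, this completes the definition. If $|S|\ge2$, then $C$ has become a single new piece, and we give it the following splitting tree. The root is the old labelling of $C$, renumbered onto $\{1,\dots,|S|\}$. The immediate subtrees are the old splitting trees of the pieces inside $C$. Label the new root by the head of $t$, and keep all other labels and data.

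The construction has three properties.

**(P1)** A type $\tau$ is determined by $\pi(\tau)$ and its support $S$. The number $|S|$ is determined by $\pi(\tau)$ and is at most the size of $\tau$.

Indeed, $S$ is empty exactly when $v$ is unused in $\pi(\tau)$, and $|S|\ge2$ exactly when the head is used. In the latter case the new root records the old labelling of $C$ up to renumbering.

**(P2)** If a subterm $t'$ contains the head, then $t'[N]$ is a subterm of $t[N]$ and the two projections agree. They also agree when $t[|L|]$ is identified with the subterm of $t[N]$ keeping the copies indexed by a nonempty set $L$.

**(P3)** A subterm $t'$ avoiding the head can be identified with a subterm of $t[N]$ by using the last copy $v_N$. Then $\pi$ is the identity on $t'$-types. If $N\ge2$, this subterm avoids the head of $t[N]$, which lies in the first copy.

Now define the *type of a nonempty set $u$ of points* in a run $(N)^\frown\rho$ by recursion on the run.

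- After an expansion, take the projection of the type of $u$ in $\rho$.
- After an output with $N\notin u$, take the type of $u$ in $\rho$.
- After an output with $N\in u$, label the first vertex by the head. Give the remaining vertices the data from the type of $u\setminus\{N\}$ in $\rho$.

**Lemma 1 (Restriction).** Let $t'$ be a subterm of $t$. Every run of $t$ has a subsequence that is a run of $t'$, in which moves keep their depths and sets of points keep their types. If $t'$ avoids the head and all entries are at least 2, the subsequence lies after the first output.

*Proof.* Induct on the length of the run. If $t'$ contains the head, keep the first move and pass to $t'[N]\subseteq t[N]$. Otherwise drop the first move and regard $t'$ as a subterm of $t[N]$. Types are preserved by definition at outputs, and by (P2) and (P3) at expansions. For the last assertion, (P3) shows that $t'$ keeps avoiding the head until the first output has been dropped. ∎

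Let $Q(x)$ be a primitive recursive bound on the number of $t$-types of size at most $x^2$, valid whenever $|t|\le x^2$. By the finite Ramsey theorem, choose $E$ to have the following further property. Whenever the subsets of size at most $x^2$ of an $E(x)$-element set receive $(x^2)^{Q(x)}$ colours, there is an $x$-element subset on which colour depends only on size.

**Lemma 2 (Canonization).** Suppose $|t|,n,K\le b^2$. Let $\rho$ be a run of $t$ that is $(s+1)$-sparse above $b$, and let $f$ colour its sets of at most $n$ points with $K$ colours. Then there is a run $\rho^*$ of $t$, $s$-sparse above $b$, such that:

1. its points are points of $\rho$, and sets of them have the same types in both runs;
2. on nonempty sets of at most $n$ of its points, $f$ depends only on the type.

*Proof.* Induct on the length of $\rho$; the empty run is trivial. Write $\rho=(N)^\frown\rho_1$. Since $N\ge b^2$, we have $|t[N]|,n,K^2\le N^2$. So the induction hypothesis applies to $\rho_1$ above $N$, with up to $K^2$ colours.

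Suppose the first move is an output. Apply the hypothesis to the colouring $u\mapsto(f(u),f(\{N\}\cup u))$, with second coordinate 0 when $|u|=n$. Prefix the resulting run by $N$. The type of a set tells whether it contains $N$ and gives the type of its other points, so it determines the colour.

Suppose the first move is an expansion. The hypothesis gives a run $\rho_2$ of $t[N]$ on which $f$ is a function $c$ of the type. Put $c=0$ on unrealized types. For $S\subseteq\{1,\dots,N\}$ with $|S|\le n$, define a function $c_S$ on $t$-types of size at most $n$ by
$$c_S(\pi(\tau))=c(\tau)\quad\text{for $\tau$ with support $S$},$$
and $c_S=0$ elsewhere. This is well defined by (P1).

Put $N^*=E^s(b)$. Since $N\ge E(N^*)$, there is a set $L$ of size $N^*$ such that $c_S$ depends only on $|S|$ for $S\subseteq L$. By Lemma 1, restrict $\rho_2$ to the copies indexed by $L$, and prefix the result by $N^*$. This is a run of $t$ that is $s$-sparse above $b$, and (P2) gives assertion 1.

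If two sets of its points have the same $t$-type, their types in $\rho_2$ have the same projection. Their supports lie in $L$ and have equal size by (P1). Hence the two sets have the same colour. ∎

### Counting types

Let $j\ge1$ and $n\ge2$. An $\omega_j(r)$-type of size $n$ amounts to a sequence $\Delta_1,\Delta_2,\ldots$, where $\Delta_1$ is a splitting tree of $P_n$ and $\Delta_{i+1}$ is a splitting tree of $\Delta_i$. The sequence stops at a one-vertex tree or at $\Delta_j$, whichever comes first. If $\Delta_j$ is reached, it carries a strictly increasing labelling by *levels* in $\{1,\dots,r\}$. Since $|\Delta_i|\le n-i$, no levels occur when $n\le j$.

The *pattern* of a type is obtained by renumbering the levels it uses as $1,2,\ldots$, in order. A type or pattern is *binary* if every vertex of every $\Delta_i$ with $i<j$ is a two-valued labelling. Let $T_j(n)$ be the number of binary patterns of size $n$, for $r\ge n$. Then
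$$T_1(n)=F_{n-1},\qquad T_2(3)=T_3(3)=2,\qquad T_3(4)=T_4(4)=11.\tag{2}$$

For $j=1$, the tree $\Delta_1$ is the tree of meets, labelled by $d$. It is recovered from the sequence (1) by repeatedly cutting at the least entries. So patterns correspond to weak orders on $n-1$ positions.

The path $P_3$ has two binary splitting trees. Each has two vertices, so the rest of the pattern is forced.

The path $P_4$ has five binary splitting trees. Four are three-vertex paths, each having two binary splitting trees. The fifth is a root with two children. It has three, since the children can be labelled $(1,2)$, $(2,1)$ or $(2,2)$. Again the rest is forced, giving $4\cdot2+3=11$.

**Lemma 3 (Binary types).** Let $j\ge2$ and $r\ge1$. Let $\rho$ be a run of $\omega_j(r+1)$ that is $(s+2j)$-sparse above $b$. There is a run of $\omega_j(r)$, $s$-sparse above $b$, whose points are points of $\rho$ and whose sets of points all have binary type in $\rho$.

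*Proof.* Call a run an *$h$-run* if all moves of depth $2,\dots,h$ have entry 2. For an $h$-run, sparsity refers only to the other entries.

First thin $\rho$ to a $j$-run of the same term, by recursion. Thin the tail. Then, if the first move has depth between 2 and $j$, restrict the tail from $t[N]$ to $t[2]$ and replace $N$ by 2. Lemma 1 and (P2) show that types and sparsity are preserved. All remaining types are binary, because vertices of $\Delta_i$ are created by projections at moves of depth $i+1$.

Next we convert an $h$-run of a Cantor normal form, $h\ge2$, into an $(h-1)$-run with the same points. The conversion follows the identity $2^{\omega\gamma+a}=\omega^\gamma\cdot2^a$. Obtain $\delta_h(t)$ from $t$ by replacing each subtree at depth $h-1$, written as $\omega\gamma+a$ with $a$ finite, by $2^a$ copies of $\gamma$. Consider a move with entry $N$.

- If its depth is less than $h$, it induces the same move on $\delta_h(t)$.
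- If its depth is $h$, it replaces $\omega\gamma+a$ by two copies of $\omega\gamma+(a-1)$. So $\delta_h(t)$ is unchanged.
- If its depth exceeds $h$, it acts inside a leftmost subtree $\omega\gamma$ with $\gamma>0$. When $\gamma=\gamma'+1$, we have $(\omega\gamma)[N]=\omega\gamma'+N$, which induces a move of depth $h$ with entry $2^N$. When $\gamma$ is a limit, $(\omega\gamma)[N]=\omega\cdot(\gamma[N'])$, where $N'=N-1$ if the least exponent of $\gamma$ is $\omega$, and $N'=N$ otherwise. This induces a move of depth greater than $h$ with entry $N'$.

We obtain an $(h-1)$-run of $\delta_h(t)$ with the same points. Each entry $N$ relevant to sparsity is replaced by a number in $[N-1,2^N]$, so the sparsity index drops by at most 2.

Apply this for $h=j,j-1,\dots,2$. We have $\delta_j(\omega_j(r+1))=\omega_j(r)$, and $\delta_h$ fixes $\omega_j(r)$ for $h<j$. ∎

## 3. Upper bounds

**Theorem 4.** Fix $j\ge1$. Every $\forall\Pi^0_3$ consequence of
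$$\mathsf{WKL}_0+\mathsf B\Sigma_2+\{\mathsf{TS}^n_k:k>T_j(n)\}+\{\mathsf{RT}^n_{<\infty,T_j(n)}:2\le n\le j\}$$
is provable in $\mathsf{RCA}_0+\mathsf I\Sigma_j$.

We use two classical facts. First, $\mathsf{RCA}_0+\mathsf I\Sigma_j$ proves that $\omega_j(r)$ is well-founded, for each standard $r$.

Second, call a proper cut $I$ of $M\models\mathsf I\Sigma_1$ *semiregular* if $Z\cap I$ is bounded in $I$ for every $M$-finite $Z$ with $|Z|\in I$. For such a cut, $(I,\mathrm{Cod}(M/I))\models\mathsf{WKL}_0$, where $\mathrm{Cod}(M/I)$ consists of the traces on $I$ of $M$-finite sets [10, 18].

*Proof.* Suppose a $\forall\Pi^0_3$ sentence is unprovable in $\mathsf{RCA}_0+\mathsf I\Sigma_j$. Take a countable nonstandard model $M$ of this theory in which the sentence fails. Thus $M\models\forall p\exists q\,\theta(p,q)$, where $\theta$ is bounded, with a number parameter $a$ and a set parameter $A$. We build a cut that preserves this statement and satisfies the displayed theory.

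**The initial run.** For every standard $r\ge1$, there is a run of $\omega_j(r)$, $r$-sparse above $a+r+j+2$, such that
$$\forall p\le x\ \exists q\le y\ \theta(p,q)\qquad\text{for all points }x<y.\tag{3}$$
To obtain it, choose each entry large enough in terms of the preceding one, using $\Sigma_1$-collection. Well-foundedness makes the process terminate. By $\Sigma_1$-overspill, such a run exists for some nonstandard $r$.

**The steps.** A *state* is a run of $\omega_j(r)$ that is $s$-sparse above $b$, where $r,s$ are nonstandard and $b\ge a+r+j+2$. Each of the following operations leads to a state whose points are among the previous points.

*(a) Advance.* Let $x$ be the first point. Deleting the head of $\omega_j(r)$ leaves $\omega_j(r-1)$. Lemma 1 gives a run of this term that is $s$-sparse above $x$. Take $x$ as the new $b$.

*(b) Canonize.* Apply Lemma 2 to an $M$-finite colouring whose arity and number of colours are at most $b$.

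*(c) Reduce colours.* Given an $M$-finite $k$-colouring of $n$-sets with $n,k$ standard, first canonize it. Colour each set $S$ of fewer than $n$ levels by the list of colours of the types using exactly the levels in $S$, indexed by their patterns. There are standardly many such lists. The finite Ramsey theorem gives a set of levels of nonstandard size on which the list depends only on $|S|$.

Restrict to these levels by Lemma 1. The colour of an $n$-set now depends only on its pattern. If $j\ge2$, apply Lemma 3. At most $T_j(n)$ colours remain.

When $n\le j$, types use no levels and the Ramsey argument on levels is unnecessary. In that case (c) works for every $k\le b$.

**The cut.** Build an external $\omega$-sequence of states, with point sets $X_0\supseteq X_1\supseteq\cdots$ and bounds $b_0\le b_1\le\cdots$. Advance infinitely often. Consider each $M$-finite colouring infinitely often, applying (b) and (c) when they are available. Put
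$$I=\{x:x\le b_i\text{ for some }i\}.$$
The advances ensure that $I$ is closed under exponentiation, that each $X_i\cap I$ is cofinal in $I$, and that $\max X_i>I$.

All singletons have the same $\omega_j(r)$-type. So every $M$-finite colouring of points whose number of colours lies in $I$ is constant on some $X_i$. Given $Z$ with $|Z|\in I$, apply this to $x\mapsto|Z\cap[0,x]|$. Then $Z$ misses $(\min X_i,\max X_i]$, so $Z\cap I$ is bounded in $I$.

Thus $I$ is semiregular. The structure $(I,\mathrm{Cod}(M/I))$ satisfies $\mathsf{WKL}_0$ and the infinite pigeonhole principle, hence $\mathsf B\Sigma_2$.

Every colouring in this structure is the restriction of an $M$-finite colouring with the same bound on colours. By (c), the sets $X_i\cap I$ witness the required Ramsey principles. Finally, $a\in I$ and $A\cap I$ is coded, and (3) gives $\forall p\exists q\,\theta$ in $I$. ∎

### Proof of Theorem A

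Take $j=1$, so that $T_1(n)=F_{n-1}$. We make two additions to the construction.

**Free sets, thin sets and rainbows.** Add the following operation, for each $M$-finite function $f$ on $n$-sets, where $n$ may be nonstandard. Colour each set $w$ of at most $2n$ points by recording, in terms of positions in $w$, all equations
$$f(u)=y,\qquad f(u)=f(u')\qquad(u,u'\in[w]^n,\ y\in w).$$
The number of colours is elementary in $n$. So if $n\in I$, we can eventually canonize this colouring. Then restrict from $\omega^r$ to $\omega^{r-1}$ by deleting the last level. Let $H$ be the set of remaining points in $I$.

Call the points having the same parent as $y$ in the canonized tree the *twins* of $y$. There are at least $b$ of them. No two elements of $H$ are twins. Hence replacing $y$ by a twin in a subset of $H$ preserves its type (1), and therefore preserves the recorded equations. The twins of $y\in H$ lie in $I$, since they precede the next element of $H$.

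If $f(u)=y\in H\setminus u$ for some $u\in[H]^n$, then $f(u)$ equals every twin of $y$, which is impossible. So $H$ is free. It follows that $f$ omits the value $\min H$ on $H\setminus\{\min H\}$.

Suppose $f$ takes each value at most $k\in I$ times in $I$, and consider a stage with $b>k$. If $u\ne u'$ in $[H]^n$ had the same value, varying a point of $u'\setminus u$ over its twins would give more than $k$ sets with that value. So $f$ is injective on $[H]^n$.

Thus the cut satisfies $\mathsf{FS}$, $\mathsf{TS}$ and $\mathsf{RRT}$. This proves $\forall\Pi^0_3$-conservation over $\mathsf{RCA}_0$, which is itself $\Pi_2$-conservative over $\mathsf{PRA}$.

**One more quantifier.** Now suppose $M\models\mathsf{RCA}_0+\mathsf B\Sigma_2+\forall p\exists q\forall e\,\theta(p,q,e)$. Following [14], replace (3) by
$$\forall p\le x\ \exists q\le y\ \forall e\le z\ \theta(p,q,e)\quad\text{for points }x<y<z\text{ with }d(x,y)<d(y,z).\tag{4}$$

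By external induction on $r$, for all $s,b$ there is a run of $\omega^r$, $s$-sparse above $b$, satisfying (4). The case $r=0$ is trivial. For $r+1$, start with $N=E^s(b)$ and append $N$ runs of $\omega^r$ as follows. If $x$ is the last entry so far, $\mathsf B\Sigma_2$ gives $b'\ge x$ with $\forall p\le x\,\exists q\le b'\,\forall e\,\theta$. Choose the next run above $b'$. The assertion that $i$ runs can be appended while keeping sparsity and (4) is $\Sigma_1$, so induction reaches $i=N$.

Overspill again gives an initial state. For $j=1$ the construction uses only Lemmas 1 and 2, so (4) is preserved. An advance passes from the first point $x$ to the last immediate subtree. Its least point $y\in I$ and greatest point $z>I$ satisfy $d(x,y)<d(y,z)$. These points $x$ are cofinal in $I$, so (4) gives $\forall p\exists q\forall e\,\theta$ in $I$. ∎

## 4. Lower bounds

To refute $\mathsf{TS}^n_k$, it suffices to find $k$ disjoint sets of $n$-tuples, each of which meets $[H]^n$ for every infinite $H$.

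A property of finite sets holds *arbitrarily far out* if it has instances with arbitrarily large minimum. For a $\Sigma_1$ property, $\mathsf{RCA}_0$ then provides an infinite sequence $D_0<D_1<\cdots$ of instances.

### Obtaining $\Sigma_2$-induction

**Proposition 5.** If $n\ge3$ and $2\le k\le F_{n-1}$, then $\mathsf{RCA}_0+\mathsf{TS}^n_k\vdash\mathsf I\Sigma_2$.

*Proof.* Suppose first that $\mathsf B\Sigma_2$ fails, so some $g:\mathbb N\to a$ has all fibres bounded. Classify $n$-tuples by the weak order of $g(x_1),\dots,g(x_{n-1})$. Every infinite set contains, arbitrarily far out, $n-1$ elements with distinct values. By the finite pigeonhole principle, there are such sets $D_1<\dots<D_{n-1}$ with the same set of values. Choosing one element from each realizes any weak order. This refutes $\mathsf{TS}^n_k$.

So $\mathsf B\Sigma_2$ holds. Suppose $\varphi$ is $\Sigma_2$, holds at 0, is preserved by successor, and fails at $a$. Choose a sequence of sets $B_i$ such that $\varphi(i)$ holds exactly when $B_i$ is bounded. Let $J=\{i:\forall i'\le i\ \varphi(i')\}$, a cut below $a$.

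For $x<y$, let $d(x,y)$ be the least $i<a$ such that $B_i$ meets $(x,y]$, or $a$ if there is none. Then:

- $d(x,z)=\min(d(x,y),d(y,z))$ for $x<y<z$;
- if $i\in J$, then $d(x,y)>i$ for all large $x$ and all $y>x$, by $\mathsf B\Sigma_2$;
- if $i\notin J$, then for each $x$ we have $d(x,y)\le i$ for all large $y$.

An *$\emptyset$-tree* is a singleton. For $i$ below every element of $L$, an *$(L\cup\{i\})$-tree* is a union of $L$-trees $C_1<\dots<C_n$ such that $d=i$ between different ones. An $L$-tree realizes every sequence in $L$ of length at most $n-1$ as the consecutive distances of a tuple. To see this, cut the sequence at the occurrences of $\min L$ and realize the blocks in separate subtrees.

Fix an infinite $H$. We claim that for each standard $p$ there is a $p$-element set $L\subseteq[0,a]\setminus J$ such that $H$ contains $L$-trees arbitrarily far out. Given such an $L$, put $i_0=\min L-1$, or $i_0=a$ if $L$ is empty. Then $i_0\notin J$. Choose $L$-trees $C_0<C_1<\cdots$ in $H$ with $d(\max C_t,\min C_{t+1})\le i_0$.

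Between any two of these trees, $d$ is constant and at most $i_0$. By the finite Ramsey theorem, arbitrarily far out there are $n$ of them with all mutual distances equal. By $\mathsf B\Sigma_2$, a single value $i\le i_0$ occurs in this way arbitrarily far out. Necessarily $i\notin J$, and $L\cup\{i\}$ proves the claim for $p+1$.

Taking $p=n-1$ shows that $H$ realizes all $F_{n-1}$ weak orders of consecutive distances. This again refutes $\mathsf{TS}^n_k$. ∎

### Gaps and true strings

For the rest of this section, work in $\mathsf{RCA}_0+\mathsf I\Sigma_2$. We use sequences $(\sigma_s)$ of strings, ordered lexicographically. The strings either have one common finite length, or are infinite binary sequences that are eventually 1.

The *gap* between $x<y$ is $\sigma(x,y)=\min\{\sigma_s:x<s\le y\}$. Thus
$$\sigma(x,z)=\min(\sigma(x,y),\sigma(y,z))\qquad(x<y<z).\tag{5}$$

For a finite string $\eta$, an *$\eta$-stage* is an $s$ such that $\sigma_s$ extends $\eta$. Call $\eta$ *true* if there are unboundedly many $\eta$-stages, but only boundedly many $s$ with $\sigma_s{\restriction}|\eta|<\eta$. The true strings form a chain closed under prefixes.

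If $\eta$ is true and $x$ is large, then $\sigma(x,y){\restriction}|\eta|\ge\eta$ for all $y>x$, with equality for all large $y$.

A finite set is *$\eta$-small* if $\sigma(x,y){\restriction}|\eta|>\eta$ for all its elements $x<y$. Both constructions below have the following property.

**(S)** For every infinite sequence $D_0<D_1<\cdots$ of nonempty finite sets, there is a true $\eta$ such that infinitely many $D_i$ are $\eta$-small.

### Obtaining full induction

Define *shapes* recursively. There is one shape of size 1 and one of size 2. A shape of size $n\ge3$ is a list $(\tau_0;\tau_1,\dots,\tau_p)$ of shapes, where $2\le p<n$, the size of $\tau_0$ is $p$, and the sizes of $\tau_1,\dots,\tau_p$ sum to $n$. Their number satisfies
$$U_n=\sum_{p=2}^{n-1}U_p\sum_{n_1+\dots+n_p=n}U_{n_1}\cdots U_{n_p}.\tag{6}$$
In particular $U_3=2$, $U_4=11$ and $U_5=88$.

**Proposition 6.** For $n\ge3$, the theory $\mathsf{RCA}_0+\mathsf I\Sigma_2+\mathsf{TS}^n_{U_n}$ proves that for every $X$, some function eventually dominates all total $X$-computable functions. Consequently it proves induction for all arithmetical formulas.

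*Proof.* Suppose there is no such function for $X$.

**The strings.** Put $\sigma_s(e)=1$ for $e\ge s$. For $e<s$, let $s'$ be the last $((\sigma_s{\restriction}e)^\frown0)$-stage before $s$, or 0 if there is none. Put $\sigma_s(e)=0$ if $\Phi^X_e(s')$ halts within $s$ steps with value less than $s$. Otherwise put $\sigma_s(e)=1$.

By $\mathsf I\Sigma_2$ there is a true string of every length, namely the least one with unboundedly many stages. If $\Phi^X_e$ is total, the true string $\eta$ of length $e+1$ ends in 0. Otherwise $s'$ would eventually be constant along the $(\eta{\restriction}e)$-stages, and the test would succeed. Hence consecutive $\eta$-stages $s'<s$ satisfy $\Phi^X_e(s')<s$.

To prove (S), put $h(x)=\max D_{x+1}$. Choose a total nondecreasing $\Phi^X_e$ exceeding $h$ infinitely often, and let $\eta$ be true of length $e+1$. If both $D_x$ and $D_{x+1}$ have a gap extending $\eta$, there are consecutive $\eta$-stages with $x\le s'<s\le h(x)$. Then $\Phi^X_e(x)<h(x)$. So infinitely many $D_i$ have no gap extending $\eta$, and all sufficiently late ones among these are $\eta$-small.

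**Shapes of tuples.** A tuple of size 1 or 2 has the unique shape of that size. For a longer tuple whose consecutive gaps are not all equal, let $e$ be the first coordinate where these gaps disagree. Cut the tuple at the gaps having 0 at $e$, obtaining blocks $B_1<\dots<B_p$.

The tuple has shape $(\tau_0;\tau_1,\dots,\tau_p)$ if each $B_i$ has shape $\tau_i$ and the tuple of block minima has shape $\tau_0$. A tuple has at most one shape.

We show by external induction on $m$ that every infinite set $H$ contains every shape of size $m$. For $m=n$, this refutes $\mathsf{TS}^n_{U_n}$.

Let $m\ge3$. Call a finite set *rich* if it contains all shapes of size less than $m$. By the induction hypothesis, every infinite set has a rich subset. A *$0$-thick* set is a rich set. An *$(a+1)$-thick* set is a union of $a$-thick sets $D_1<\dots<D_q$ whose minima form a rich set.

By $\Pi_2$-induction on $a$, the set $H$ contains $a$-thick sets arbitrarily far out. For the successor step, take an infinite sequence of $a$-thick sets and find a rich set of their minima.

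*Claim.* Let $\lambda$ map the pairs of an $a$-thick set to $[0,a]$, with $\lambda(x,z)=\max(\lambda(x,y),\lambda(y,z))$ for $x<y<z$. Then $\lambda$ is constant on a rich subset.

The case $a=0$ is trivial. For $a+1$, if some constituent $D_i$ omits the value $a+1$, apply induction inside it. Otherwise $\lambda$ equals $a+1$ on all pairs of minima. This proves the claim.

Choose $D_0<D_1<\cdots$ in $H$ with each $D_a$ being $a$-thick, and take $\eta$ from (S). On an $\eta$-small set, let $\lambda(x,y)$ be the first coordinate where $\sigma(x,y)$ differs from $\eta$. By (5), the claim applies to each $\eta$-small $D_a$ with $a\ge|\eta|$.

By the infinite pigeonhole principle, we obtain one $e$ with $\eta(e)=0$ and rich sets $C_0<C_1<\cdots$ in $H$, all of whose internal gaps extend $(\eta{\restriction}e)^\frown1$. Thin the sequence so that the gaps between consecutive sets extend the true string $(\eta{\restriction}e)^\frown0$. By (5), the gap between points of two different $C_i$ then depends only on the two sets.

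Let $(\tau_0;\tau_1,\dots,\tau_p)$ have size $m$. By the induction hypothesis, choose $C_{i_1}<\dots<C_{i_p}$ whose minima have shape $\tau_0$. Inside each $C_{i_t}$, choose a tuple of shape $\tau_t$. Their union has the required shape. This completes the induction and proves domination.

**Induction.** That domination yields full induction is known [8, 1]; here is the argument. If $h$ dominates all total $X$-computable functions and $\theta$ is bounded, then
$$\forall p\exists q\,\theta(i,p,q,X)\iff\exists c\,\forall p\,\exists q\le h(p)+c\ \theta(i,p,q,X).$$
So the $\Sigma_2$ predicates with set parameters are closed under negation. They therefore include all arithmetical predicates, and $\mathsf I\Sigma_2$ gives full arithmetical induction. ∎

**Lemma 7.** $U_{m+1}\ge F_m$ for all $m\ge4$.

*Proof.* For $m=4$ this is $88\ge75$. Let $m\ge5$, and recall that $F_m=\sum_{i<m}\binom miF_i$ with $F_0=1$. In (6) for $n=m+1$, bound every inner product below by 1, except those for the compositions $(1,m)$ and $(m,1)$. This gives
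$$U_{m+1}\ge\sum_{i=1}^{m-1}\binom miU_{i+1}+2(U_m-1).$$
We have $U_2=F_1$, $U_3=F_2-1$ and $U_4=F_3-2$. So by induction,
$$U_{m+1}-F_m\ge 2U_m-3-\binom m2-2\binom m3.$$
The right side is nonnegative for $m\ge5$, because $U_m\ge F_{m-1}\ge(m-1)!$. ∎

### Obtaining $\Sigma_3$-induction

**Proposition 8.** $\mathsf{RCA}_0+\mathsf{TS}^4_{13}\vdash\mathsf I\Sigma_3$.

*Proof.* Proposition 5 gives $\mathsf I\Sigma_2$. Suppose $\varphi$ is $\Sigma_3$, holds at 0, is preserved by successor, and fails at $a$. Choose an array of sets $R_{i,v}$ such that $\varphi(i)$ holds exactly when some $R_{i,v}$ is unbounded.

Define $\sigma_s\in\mathbb N^{a+1}$ recursively. Let $s'$ be the last $(\sigma_s{\restriction}i)$-stage before $s$, or 0. Let $\sigma_s(i)$ be the least $v<s$ such that $R_{i,v}$ meets $(s',s]$, or $s$ if there is none.

Let $\eta$ be true of length $i\le a$. If $\eta^\frown v$ is true, then $R_{i,v}$ is unbounded. Conversely, if $\varphi(i)$ holds, $\mathsf I\Sigma_2$ gives a least $v$ with $R_{i,v}$ unbounded, and $\eta^\frown v$ is true by $\mathsf B\Sigma_2$. It follows that the lengths of true strings form a cut $J$ below $a$.

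Suppose (S) fails for $(D_i)$. Then $\eta$ is true exactly when almost all $D_i$ have a gap extending $\eta$ and only boundedly many $s$ satisfy $\sigma_s{\restriction}|\eta|<\eta$. This makes $J$ a $\Sigma_2$-definable proper cut, contradicting $\mathsf I\Sigma_2$. So (S) holds.

Write $\alpha\wedge\beta$ for the length of the longest common prefix of two strings. Consider a quadruple with consecutive gaps $g_1,g_2,g_3$. If they are distinct, list them as $\alpha<\beta<\gamma$ and put $p=\alpha\wedge\beta$ and $q=\beta\wedge\gamma$. Define thirteen classes:

- **(i)** The gaps are distinct and $p>q$. This gives six classes, one for each order of the gaps.
- **(ii)** $g_2<g_1,g_3$ and $g_1\wedge g_2=g_3\wedge g_2$. This is one class.
- **(iii)** The gaps are strictly monotone and $p=q$. This gives two classes.
- **(iv)** The gaps are distinct, the least is first or last, and $p<q$. This gives four classes, one for each order.

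The classes are disjoint; for (i) and (ii), note that in (i) we have $\alpha\wedge\gamma=q<\alpha\wedge\beta$. We show that each class occurs in every infinite $H$.

*(i)* By (S), for some true $\eta_1$ there are $\eta_1$-small pairs in $H$ arbitrarily far out. Join two of them by a gap extending $\eta_1$. Such quadruples occur arbitrarily far out, so infinitely many are $\eta_2$-small for some true $\eta_2$. This $\eta_2$ must extend $\eta_1$. Join two of these quadruples by a gap extending $\eta_2$.

The resulting eight points form a complete binary tree with three levels of gaps. Its subquadruples realize one gap from each level in each of the six orders. Each such subquadruple has $p\ge|\eta_1|>q$.

*(ii)* Infinitely many of the $\eta_1$-small pairs have gaps that leave $\eta_1$ at the same coordinate. Join two of them by a gap extending $\eta_1$.

*(iii)* For every $m$, every infinite set contains, arbitrarily far out, $m$-tuples with strictly increasing consecutive gaps. The same holds for strictly decreasing gaps. This follows by $\Pi_2$-induction on $m$. By (S), take the tuples to be $\eta$-small. Then add a point on the left or right, respectively, across a gap extending $\eta$.

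Take $m$ large relative to $a$. The finite Ramsey theorem gives three of the gaps with all pairwise values of $\wedge$ equal. By (5) and monotonicity, they are the consecutive gaps of a subquadruple.

*(iv)* Fix one of the two strict orders for a pair of gaps. Consider the following $\Pi_2$ property of $i$: arbitrarily far out, $H$ contains triples whose gaps are in this order and satisfy $g_1\wedge g_2\ge i$.

It holds for each $i\in J$. Indeed, apply the first assertion in (iii) to an infinite subset of $H$ all of whose gaps extend the true string of length $i$. By $\mathsf I\Sigma_2$, the property also holds for some $i>J$.

By (S), infinitely many triples for this $i$ are $\eta$-small for some true $\eta$. Add a point on either side across a gap extending $\eta$. The new gap is least, and $p<|\eta|<i\le q$.

All thirteen classes occur in $H$, contradicting $\mathsf{TS}^4_{13}$. ∎

## 5. The classification

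*Proof of Theorem B.* The first row follows from Theorem A. For the second and third rows, Theorem 4 and (2) give the upper bounds, and Propositions 5 and 8 give the lower bounds.

The remaining cases are $n=3$ with $k=2$, $n=4$ with $k\le11$, and $n\ge5$ with $k\le F_{n-1}$. By Lemma 7, all satisfy $k\le\min(F_{n-1},U_n)$. Propositions 5 and 6 therefore give full arithmetical induction. Conversely, $\mathsf{ACA}_0$ proves each $\mathsf{TS}^n_k$ and is conservative over $\mathsf{PA}$.

Well-foundedness of a fixed ordinal notation is a $\forall\Pi^0_3$ statement. So the ordinals are those of the comparison theories. ∎

*Proof of Theorem C.* Apply Theorem 4 with $j=n$ and $\ell_n=T_n(n)$. The theory contains $\mathsf I\Sigma_n$ by [15], and (2) gives $\ell_3=2$ and $\ell_4=11$. For smaller $\ell$, the principle implies $\mathsf{TS}^3_2$ or $\mathsf{TS}^4_{11}$, respectively, and it is provable in $\mathsf{ACA}_0$. ∎

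## 6. Proof of Theorem D

We transfer the thin set theorem to a definable cut, an idea used for Ramsey's theorem in [12]. Since $\mathsf{TS}^n_k$ implies $\mathsf{TS}^3_k$, we may assume $n=3$. We need two published results.

- Under $\mathsf B\Sigma_2$, any two disjoint bounded $\Sigma_2$-definable sets are separated by a coded finite set (Chong and Mourad [4]; see also [6]).
- Some computable $c_0:[\omega]^2\to k$ takes all $k$ colours on every infinite $\Delta_2$ set. This follows by truncating the colouring in [2] that has no infinite $\Sigma_2$ thin set.

Put $a_0[s]=a$. Let $a_{i+1}[s]$ be the least number above $a_i[s]^2$ that bounds the running times of all programs with code at most $a_i[s]$ that halt within $s$ steps. Let $g(a,x,s)$ be the least $i<a$ with $x\le a_i[s]$, or $a$ if there is none. This function is primitive recursive. Let $\Psi$ be the following sentence.

> For every $a$, suppose $g(x)=\lim_s g(a,x,s)$ exists for all $x$, is nondecreasing, and is not eventually constant. Then for every coded $c:[a+1]^2\to k$ there are a coded set $S$ and a colour $i<k$ such that $g(x)\in S$ for arbitrarily large $x$, and $c$ omits $i$ on $S\cap\operatorname{ran}g$.

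The hypothesis on $g$ is $\Pi_3$ and the assertion that $S,i$ exist is $\Sigma_4$. So $\Psi$ is $\Pi_5$.

**$\mathsf{RCA}_0+\mathsf B\Sigma_2+\mathsf{TS}^3_k$ proves $\Psi$.** Colour $x<y<s$ by $c(\{g(a,x,s),g(a,y,s)\})$, using colour 0 if the two values coincide. Let $H$ be infinite and omit colour $i$. Taking $s\in H$ large shows that $c$ omits $i$ on $g[H]$.

The set $g[H]$ is $\Sigma_2$. So is $\operatorname{ran}g\setminus g[H]$: to verify that a value $p$ is missed, find $y$ with $g(y)>p$ and check the elements of $H$ below $y$, using $\mathsf B\Sigma_2$. A coded set separating these two sets is the required $S$.

**$\mathsf{RCA}_0+\mathsf B\Sigma_2$ does not prove $\Psi$.** The Henkin construction gives a nonstandard $K\models\mathsf{PA}$ with a $\Delta_2$ diagram. Fix a nonstandard $a\in K$, let $a_i=\lim_s a_i[s]$ in $K$, and put $M=\bigcup_{i\in\omega}[0,a_i]$.

Then $M$ is a proper $\Sigma_1$-elementary initial segment of $K$, so $M\models\mathsf B\Sigma_2$ by underspill. With its $\Delta_1$-definable sets, it is a model of $\mathsf{RCA}_0+\mathsf B\Sigma_2$.

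In $M$, the limit $g(x)$ exists and is the least $i$ with $x\le a_i$. Its range is $\omega$. Choose a coded $c$ extending $c_0$. If $\Psi$ held in $M$, then $S\cap\omega$ would be an infinite set on which $c_0$ omits a colour. But $S\cap\omega$ is computable from the diagram of $K$, so it is $\Delta_2$. This contradicts the choice of $c_0$. ∎
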